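\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wmax}{w_{\max}}
\newcommand{\op}[1]{\texttt{#1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Out}{out}
\DeclareMathOperator{\In}{in}

\begin{document}
\title{Min-Balancing to high accuracy in almost-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\small
Min-Balancing asks for the vertex potential that maximizes the smallest reduced weight of a digraph, then the second smallest, and so on. Its first level is Min-Mean-Cycle, and its solution is the zero-temperature limit of Matrix Balancing. Min-Mean-Cycle can now be solved in near-linear time, but the published bound for Min-Balancing has stood at $O(mn+n^2\log n)$ since 1991, and the faster approximations depend polynomially on the accuracy. We give a deterministic algorithm that computes the solution to additive error $\eps$ in $m^{1+o(1)}\log(\Wmax/\eps)$ time on every strongly connected digraph. It also finds the exact solution in almost-linear expected time when the weights are slightly perturbed at random. As consequences we obtain almost-linear time, high-accuracy algorithms for $\ell_\infty$ Matrix Balancing, for absolutely minimal Lipschitz extension on graphs, and for the nucleolus of assignment games. The main idea is to let all of the nested linear programs that define the problem share a single barrier function.
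\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be a strongly connected weighted digraph with $n$ vertices and $m$ edges. A \emph{potential} $p\in\R^V$ gives the edge $e=(i,j)$ the \emph{reduced weight} $r_e(p)=w_e+p_i-p_j$. The \emph{Min-Balancing} problem is to maximize the smallest reduced weight, subject to that the second smallest, and so on. Its solution $p^*$ is unique up to adding a constant, and is characterized by
\begin{equation}
\min_{e\text{ leaving }S} r_e(p^*)=\min_{e\text{ entering }S} r_e(p^*)\qquad\text{for all }\emptyset\neq S\subsetneq V.
\tag{BAL}\label{BAL}
\end{equation}
We call $r_e(p^*)$ the \emph{level} of $e$. By LP duality, the lowest level is the value of Min-Mean-Cycle.

The problem appears in several fields. In numerical linear algebra it is Matrix Balancing in the $\ell_\infty$ norm, with a condition on every cut~\cite{SS}. In chip design it distributes timing slack~\cite{AKSV}, and in algorithm design it preprocesses digraphs for shortest-path computations~\cite{OV}. On undirected graphs with boundary values it becomes absolutely minimal Lipschitz extension, which is used in semi-supervised learning~\cite{KRSS} and gives the values of bidding and tug-of-war games~\cite{LLPSU,PSSW}. It also contains the nucleolus of assignment games~\cite{SR}.

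The first level is by now well understood. Altschuler and Parrilo~\cite{AP} approximated Min-Mean-Cycle in near-linear time on graphs of low diameter, by reducing it to Matrix Balancing. Later work on shortest paths gave exact near-linear time algorithms for all graphs with integer weights~\cite{BNW,BCF}. This progress has not carried over to the other levels. The classical method finds a minimum mean cycle, contracts it, and repeats. It solves up to $n-1$ linear programs, each defined by the solution of the one before, so even a linear-time subroutine would only match the $\tilde O(mn)$ bound of Young, Tarjan and Orlin~\cite{YTO}.

We show that all levels together can be computed to high accuracy in almost the time needed for one.

\subsection{Contributions}

Write $\Wmax=\max_e|w_e|$. Runtimes count arithmetic operations and comparisons.

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
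There is a deterministic algorithm that, given $G$ and $\eps>0$, computes $p^*$ and all levels to additive error $\eps$ in $m^{1+o(1)}\log(2+\Wmax/\eps)$ time.
\end{theorem}

To our knowledge, this is the first algorithm that reaches inverse-polynomial accuracy in $O((mn)^{1-c})$ time for a constant $c>0$. It makes no assumption on the diameter or the density. It also yields exact solutions unless two levels nearly coincide.

\begin{theorem}[Informal version of Theorems~\ref{thm:exact} and~\ref{thm:smooth}]
The exact solution can be computed in $m^{1+o(1)}\log(2+\Wmax/\gamma)$ time, where $\gamma$ is the smallest difference between two distinct levels. If the weights are independent, lie in $[-1,1]$, and have densities at most $\phi$, then the expected time is $m^{1+o(1)}\log(2+\phi)$ on every graph.
\end{theorem}

\paragraph*{Discussion}
\begin{description}
\item \underline{Implications.} Our results allow each edge to have a transit time. This gives almost-linear time algorithms, with logarithmic dependence on the accuracy, for $\ell_\infty$ Matrix Balancing, Lipschitz extension, and the nucleolus of assignment games (\S\ref{ssec:apps}). For Matrix Balancing the dependence on the range of the entries is doubly logarithmic.

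\item \underline{Entropic regularization.} The approach of~\cite{AP} balances the matrix with entries $e^{-\eta w_e}$, and its cost grows with $\eta$. As $\eta\to\infty$ the balancing potential converges to $p^*$ (see \S\ref{ssec:basic}). Our algorithm computes this limit directly.

\item \underline{Why approximate?} The exact levels can be too long to write down. Take vertices $z,v_0,\dots,v_k$, edges $(z,v_i)$ and $(v_i,v_{i-1})$ of weight $0$, and an edge $(v_0,z)$ of weight $-2$. By Lemma~\ref{lem:cycles}, the solution is $p^*_z=0$ and $p^*_{v_i}=2^{-i}$. The levels are $-1,-\frac12,\dots,-2^{-k}$, which as fractions occupy $\Omega(n^2)$ bits although $m=O(n)$.

\item \underline{Limitations.} We do not improve the worst-case bound for exact computation, since $\gamma$ can be exponentially small. The algorithm uses the dynamic data structure of~\cite{CKLMP} as a black box. Unlike the algorithm of~\cite{AP}, it is neither practical nor memory-optimal.
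\end{description}

\subsection{Approach}

\paragraph*{Step 1: optimization}
The main step reaches inverse-polynomial accuracy. We impose the constraints $r_e(p)\ge\lambda$ and raise $\lambda$. When a constraint becomes nearly tight for every feasible potential, we \emph{freeze} it, meaning that its right-hand side stops rising. The value at which an edge freezes estimates its level.

We never maintain a feasible potential. We maintain only a positive circulation $f$ that approximately minimizes a barrier function $\Phi$. The flow $f_e$ is then about the reciprocal of the slack of $e$, so an edge can be frozen when its flow is large. Three facts make this efficient.
\begin{itemize}
\item Raising a right-hand side only \emph{lowers} $\Phi$, and freezing does not change it. So $\Phi$ is never reset between levels, and its range over the whole run is $O(m\log m)$.
\item An edge needs attention only after $\lambda$ has moved by a constant fraction of its slack. At that moment its update lowers $\Phi$ by a constant. The remaining work consists of pushing flow around cycles, and each push lowers $\Phi$ by $m^{-o(1)}$.
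\item Errors do not compound across levels. For each cut we examine one moment, namely the first at which an edge of that cut freezes. Flow conservation at that moment shows that the cut ends up nearly balanced.
\end{itemize}

\paragraph*{Step 2: refinement}
Condition~\eqref{BAL} depends only on the order of the reduced weights. Given an approximate solution, we may therefore shrink the large gaps between them. The remaining error becomes the solution of a new instance with a polynomial range, to which Step 1 applies again. Once the order of the levels is visible, a combinatorial pass recovers their exact values.

\subsection{Prior work}

\subsubsection{Exact algorithms}
Schneider and Schneider~\cite{SS} proved existence and uniqueness, and solved the problem by repeated calls to Karp's algorithm~\cite{Karp}. Young, Tarjan and Orlin~\cite{YTO} merged these calls into one parametric shortest-path computation. For Lipschitz extension, Kyng, Rao, Sachdeva and Spielman~\cite{KRSS} obtained the same bound in expectation. The almost-linear time algorithms for minimum-cost flow~\cite{CKLPPS} and for shortest paths with real weights~\cite{HLLZ} solve a single linear program, and do not address a sequence of them.

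\subsubsection{Approximation algorithms}
For nonnegative weights, Orlin and V\'egh~\cite{OV} satisfy~\eqref{BAL} up to a factor $1+\eps$, in time linear in $1/\eps$. Schulman and Sinclair~\cite{SchSin} analyze Osborne's iteration, which enforces~\eqref{BAL} only for single vertices. Their bound is cubic in $n$. One can also apply the Matrix Balancing solvers of~\cite{CMTV,CKLPPS} with $\eta\approx(\log m)/\eps$. Balancing every cut then requires precision $e^{-\Theta(\eta\Wmax)}$, which makes the runtime polynomial in $\Wmax/\eps$. Table~\ref{tab} compares the main bounds.

\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|}
\hline
\textbf{Author}&\textbf{Guarantee}&\textbf{Runtime}\\\hline
Schneider and Schneider~\cite{SS}&exact&$O(mn^2)$\\\hline
Young, Tarjan and Orlin~\cite{YTO}&exact&$O(mn+n^2\log n)$\\\hline
Orlin and V\'egh~\cite{OV}&factor $1+\eps$ on each cut&$\tilde O(m\sqrt n/\eps)$\\\hline
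This paper (Theorem~\ref{thm:main})&additive error $\eps$&$m^{1+o(1)}\log(\Wmax/\eps)$\\\hline
This paper (Theorem~\ref{thm:smooth})&exact, perturbed weights&$m^{1+o(1)}\log(2+\phi)$ expected\\\hline
\end{tabular}
\caption{\small Runtimes for Min-Balancing.}\label{tab}
\end{table}

\subsubsection{Techniques}
Raising a common threshold and fixing the tight constraints is the classical scheme of~\cite{SS,YTO}. Lowering a barrier along minimum-ratio cycles is the $\ell_1$ interior-point method of~\cite{CKLPPS}, and our estimate for a single push follows theirs. That such a method tolerates edge insertions was observed in~\cite{BLS} and exploited in~\cite{CKLMP}. Our contribution is to run all levels against one barrier, through the freezing rule, the lazy updates, and the cut-by-cut error analysis. Our smoothed analysis is an isolation argument in the style of~\cite{BV}.

\subsection{Roadmap}
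\S\ref{sec:prelim} collects basic facts and states the data structure. \S\ref{sec:frame} gives the framework, whose two steps are implemented in \S\ref{sec:opt} and \S\ref{sec:refine}. \S\ref{sec:final} proves the main theorems and derives the applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The graph $G$ is strongly connected and has $n\geq2$ vertices. Parallel edges are allowed. Loops are discarded, since their reduced weights are constant. From now on each edge has a \emph{transit time} $t_e\in[1,T]$, where $T\le m^{O(1)}$, and we define
\[
r_e(p):=\frac{w_e+p_i-p_j}{t_e}\qquad\text{for }e=(i,j).
\]
The introduction described the case $t\equiv1$. A \emph{cut} is a set $\emptyset\ne S\subsetneq V$, and $\Out(S)$ and $\In(S)$ are the edges leaving and entering it. The \emph{imbalance} of $p$ is
\[
\max_{\text{cuts }S}\ \Big|\min_{e\in\Out(S)}r_e(p)-\min_{e\in\In(S)}r_e(p)\Big|,
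\]
and $p$ is \emph{balanced} if its imbalance is zero. Errors are measured by $\osc(z):=\max_iz_i-\min_iz_i$. Note that $|r_e(p)-r_e(p')|\le\osc(p-p')$.

Cycles are directed and simple, and $x(C):=\sum_{e\in C}x_e$. A \emph{circulation} is a vector in $\R^E$, of any signs, that conserves flow at every vertex. Logarithms are natural.

\subsection{Basic properties of Min-Balancing}\label{ssec:basic}

These facts are essentially classical~\cite{SS}. We prove them in order to cover transit times. For $z\in\R^V$, a \emph{threshold cut} is a cut of the form $S=\{i:z_i>\tau\}$, and its \emph{jump} is $\min_{i\in S}z_i-\max_{j\notin S}z_j$. If $z$ is not constant, some threshold cut has jump at least $\osc(z)/(n-1)$.

\begin{lemma}[Stability]\label{lem:stable}
If $p^*$ is balanced and $p$ has imbalance at most $\beta$, then $\osc(p-p^*)\le nT\beta/2$.
\end{lemma}
\begin{proof}
Let $S$ be a threshold cut of $p-p^*$ with jump $J$. Passing from $p^*$ to $p$ raises $r_e$ by at least $J/T$ on $\Out(S)$, and lowers it by at least $J/T$ on $\In(S)$. Hence $2J/T\le\beta$.
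\end{proof}

\begin{lemma}[Existence and uniqueness]\label{lem:exist}
Up to adding a constant, there is exactly one balanced potential $p^*$. It is the unique lexicographic maximizer of the vector $r(p)$ sorted in increasing order.
\end{lemma}
\begin{proof}
Fix $p$ to be zero at one vertex. By strong connectivity, the set $\{p:\min_er_e(p)\ge\min_er_e(0)\}$ is compact. The sorted coordinates are continuous, so maximizing them in turn gives a lexicographic maximizer $p$. Suppose that some cut has $\nu:=\min_{\Out(S)}r_e(p)<\min_{\In(S)}r_e(p)$. Raising $p$ slightly on $S$ moves every edge of the cut strictly above $\nu$ and changes no other edge. This is a lexicographic improvement. The reverse inequality is excluded by considering $V\setminus S$. Thus every maximizer is balanced, and Lemma~\ref{lem:stable} gives uniqueness.
\end{proof}

\begin{lemma}[Cycle characterization]\label{lem:cycles}
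A potential $p$ is balanced if and only if every edge $e$ lies on a cycle whose edges $e'$ all satisfy $r_{e'}(p)\le r_e(p)$.
\end{lemma}
\begin{proof}
If the condition holds, then the cycle of the lowest edge of a cut crosses that cut in both directions, so the two minima agree. Conversely, suppose it fails for $e=(i,j)$. Let $S$ be the set reachable from $j$ through edges of value at most $r_e(p)$. Then $e$ enters $S$, while every edge leaving $S$ has a larger value.
\end{proof}

Lemma~\ref{lem:stable} also explains the link with~\cite{AP}. Let $t\equiv1$, and suppose that the numbers $e^{-\eta r_e(p)}$ form a circulation, which is the Matrix Balancing condition. Then $p$ has imbalance at most $(\log m)/\eta$, and so $\osc(p-p^*)\le n(\log m)/(2\eta)$.

\subsection{Dynamic minimum-ratio cycles}

Our main external tool is due to Chen, Kyng, Liu, Meierhans and Probst Gutenberg. For lengths $\ell\in\R_{>0}^E$, write $\|\Delta\|_\ell:=\sum_e\ell_e|\Delta_e|$.

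\begin{theorem}[Minimum-ratio cycle solver~\cite{CKLMP}]\label{thm:ds}
For some $K=m^{o(1)}$ with $K\ge1$, there is a deterministic data structure with the following interface. It is initialized with an $m$-edge graph, lengths $\ell\in\R^E_{>0}$, gradients $g\in\R^E$, a circulation $f$, and parameters $q,\xi\in(0,1)$. It stores $f$ implicitly.
\begin{itemize}
\item $\op{Flow}(e)$ returns $f_e$.
\item $\op{Update}(e)$ assigns a new length and gradient to $e$. We write $\bar f_e$ for the value of $f_e$ at the last update of $e$, or at initialization.
\item $\op{Step}()$ does one of two things. Either it \emph{certifies} that $g^T\Delta\ge-Kq\|\Delta\|_\ell$ for every circulation $\Delta$. Or it \emph{pushes}: it adds to $f$ a circulation $\Delta$ with $g^T\Delta=-q\xi$ and $\|\Delta\|_\ell\le\xi$, and reports a set of edges containing every $e$ with $\ell_e|f_e-\bar f_e|>\xi$.
\end{itemize}
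Suppose that reported edges are updated before the next $\op{Step}$, and that $\ell_e$, $1/\ell_e$, $|g_e|$, $1/q$ and $1/\xi$ stay below $m^{O(1)}$. Then $N\le m^{O(1)}$ operations take $O((m+N)K)$ time, and the number of reports is at most $K$ times the number of pushes.
\end{theorem}

This is the fully dynamic minimum-ratio cycle structure of~\cite{CKLMP} together with its flow-maintenance layer, run with step size $q\xi$. An update is a deletion followed by an insertion. The flow and the reports are maintained by dynamic trees, as in~\cite{CKLPPS}. Since the structure is deterministic, the updates may depend on its answers. See~\cite{KMPS} for a recent simpler approach to dynamic minimum-ratio cycles.

\section{Algorithmic framework}\label{sec:frame}

Algorithm~\ref{alg:frame} halves an error bound $\theta$ in each round. Only the weights change between rounds. The graph and the transit times stay fixed.

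\begin{algorithm}[H]
\caption{Framework for Min-Balancing to accuracy $\eps$.}\label{alg:frame}
\begin{algorithmic}[1]
\State $p\gets0$, $\theta\gets nT\Wmax$
\While{$\theta>\eps$}
\State Find weights $\tilde w$ with $|\tilde w_e|\le3mT\theta$ for which $p^*-p$ is balanced \Comment{Compression}\label{line:compress}
\State Find $z$ with $\osc(z-\tilde p)\le\theta/2$, where $\tilde p$ is balanced for $\tilde w$ \Comment{Optimization}\label{line:opt}
\State $p\gets p+z$, $\theta\gets\theta/2$
\EndWhile
\State \Return $p$
\end{algorithmic}
\end{algorithm}

\begin{obs}[Guarantee for Algorithm~\ref{alg:frame}]\label{obs:frame}
At the start and at the end of every round, $\osc(p-p^*)\le\theta$.
\end{obs}

Indeed, the zero potential has imbalance at most $2\Wmax$, so the claim holds initially by Lemma~\ref{lem:stable}. Each round preserves it because $\tilde p=p^*-p$ up to a constant. The optimization step only has to gain a factor $6mT$ relative to the size of its input weights.

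\section{Efficient optimization of all levels}\label{sec:opt}

\begin{theorem}[Efficient optimization]\label{thm:opt}
Given $W\ge\Wmax$ and $1\le R\le m^{O(1)}$, a potential $p$ with $\osc(p-p^*)\le W/R$ can be computed deterministically in $m^{1+o(1)}$ time.
\end{theorem}

Scaling the weights scales $p^*$ by the same factor, so we assume that $W=\omega:=1/(9mT)$. We fix a parameter $\delta$ with $m^{-O(1)}\le\delta\le\omega$, to be chosen at the end, and put
\[
B:=m+m\log(4m/\delta)=O(m\log m).
\]

\subsection{The barrier}

Each edge has a \emph{threshold} $a_e$, which stands for the constraint $r_e(p)\ge a_e$. Define the \emph{cost} $c_e:=w_e-a_et_e$. The constraints are feasible exactly when no cycle has negative cost. For a positive circulation $f$, let
\[
\Phi:=\sum_{e\in E}\Big(c_ef_e+\frac1{f_e}-\log f_e\Big),
\qquad\text{so that}\qquad
\frac{\partial\Phi}{\partial f_e}=c_e-\sigma(f_e),\quad\sigma(x):=\frac1x+\frac1{x^2}.
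\]
At a minimizer of $\Phi$ there is a potential under which each constraint has slack $c_e+p_i-p_j=\sigma(f_e)$. This motivates using $\sigma(f_e)$ as an estimate of the slack. The term $1/f_e$ serves to keep the flows polynomially bounded from below.

\begin{lemma}[Range of the barrier]\label{lem:range}
Let $f$ be a positive circulation. Suppose that $\Phi\le2m$ and that $c(C)\ge\delta/2$ for every cycle $C$. Then
\[
\Phi\ge2m-B,\qquad c^Tf\le2B,\qquad 1/B\le f_e\le4B/\delta\quad\text{for all }e.
\]
\end{lemma}
\begin{proof}
Let $F=\max_ef_e$. Write $f$ as a nonnegative combination of cycles. The coefficients sum to at least $F$, so $c^Tf\ge\delta F/2$. Applying $\log x\le x-1$ to $x=\delta F/(4m)$ gives
\[
\sum_e\log f_e\le m\log F\le m\log(4m/\delta)-m+\delta F/4\le B-2m+\tfrac12c^Tf.
\]
Therefore $\Phi\ge2m-B+\frac12c^Tf+\sum_e1/f_e$. The last two terms are positive, and they sum to at most $B$ because $\Phi\le2m$. All the claims follow.
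\end{proof}

\subsection{The sweep}

Algorithm~\ref{alg:sweep} keeps a global value $\lambda$ and marks each edge as \emph{active} or \emph{frozen}. The threshold of an active edge follows $\lambda$ lazily, and that of a frozen edge never changes. Frozen edges remain in the graph, and their flows and lengths continue to change. We use Theorem~\ref{thm:ds} with
\[
q:=\frac1{4K},\qquad\xi:=\frac q{10}\le\frac1{40},\qquad\ell_e:=\sigma(\bar f_e),\qquad g_e:=c_e-\ell_e.
\]
The operation $\op{Refresh}(e)$ first sets $a_e\gets\lambda$ if $e$ is active. It then reads $\bar f_e\gets\op{Flow}(e)$ and updates $\ell_e$ and $g_e$ by these formulas. The \emph{deadline} of an active edge is
\[
d_e:=a_e+\frac{\ell_e}{4t_e}.
\]

For the initial circulation, fix a root with an in-arborescence and an out-arborescence. For each edge $(i,j)$, send one unit along that edge, then from $j$ to the root, and then from the root to $i$. The sum $f^0$ satisfies $1\le f^0_e\le3m$. It can be computed in $O(m)$ time by subtree sums.

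\begin{algorithm}[H]
\caption{$\op{Sweep}$: estimates the level of every edge.}\label{alg:sweep}
\begin{algorithmic}[1]
\State $\lambda\gets-2\omega$, $f\gets f^0$; make every edge active, with $a_e\gets\lambda$
\Loop
\Repeat
\State Call $\op{Step}()$, and $\op{Refresh}$ every reported edge \Comment{Push}
\Until{$\op{Step}$ certifies}
\State Freeze every active edge with $\ell_e\le\delta$ \Comment{Freeze}\label{line:freeze}
\If{no edge is active} \Return $(a_e)_{e\in E}$ \EndIf
\State Pick an active $e$ with smallest deadline; $\lambda\gets d_e$; $\op{Refresh}(e)$ \Comment{Advance}
\EndLoop
\end{algorithmic}
\end{algorithm}

For the analysis, let $\hat c_e:=w_e-\lambda t_e$ if $e$ is active, and $\hat c_e:=c_e$ if $e$ is frozen. These are the costs that would result from refreshing every edge. We regard a push and the refreshes that follow it as a single operation.

\begin{lemma}[Invariants]\label{lem:inv}
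The following hold initially and after every push, freeze and advance.
\begin{enumerate}
\item[(I1)] $f$ is a positive circulation, and $\ell_e|f_e-\bar f_e|\le\xi$ for every $e$.
\item[(I2)] $a_e\le\lambda\le d_e$ for every active $e$. In particular, $\hat c\le c$.
\item[(I3)] $\hat c(C)\ge\delta/2$ for every cycle $C$.
\item[(I4)] $\Phi\le2m$.
\end{enumerate}
Moreover, $\lambda$ and the thresholds never decrease, and $\Phi$ never increases. A push lowers $\Phi$ by at least $q^2/20$, and an advance lowers it by at least $1/5$.
\end{lemma}

\begin{proof}
We use throughout that $\ell_e\ge1/\bar f_e$. Together with (I1), this gives
\begin{equation}\label{eq:lf}
\ell_ef_e\ge1-\xi.
\end{equation}

\emph{Initialization.} (I1) and (I2) are immediate. Every cost lies in $[\omega,3\omega T]$, which gives (I3). Also $\Phi\le m\cdot3\omega T\cdot3m+m=2m$.

\emph{Push.} Let $\Delta$ be the added circulation. For $s\in[0,1]$ we have
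\[
|f_e+s\Delta_e-\bar f_e|\le2\xi/\ell_e\le2\xi\bar f_e.
\]
So the flow stays positive, and $\sigma(f_e+s\Delta_e)/\ell_e$ lies between $(1+2\xi)^{-2}$ and $(1-2\xi)^{-2}$. Since $\xi\le1/40$, this ratio is within $5\xi$ of $1$. The change in $\Phi$ is therefore
\[
\int_0^1\sum_e\Delta_e\big(c_e-\sigma(f_e+s\Delta_e)\big)\,ds
\;\le\;g^T\Delta+5\xi\|\Delta\|_\ell\;\le\;-q\xi+5\xi^2\;=\;-\frac{q^2}{20}.
\]
Refreshing the reported edges restores (I1). It preserves (I2), because a refreshed active edge has $a_e=\lambda$ and the other deadlines are unchanged. It can only raise thresholds, which lowers costs and hence lowers $\Phi$. It does not affect $\hat c$.

\emph{Freeze.} This changes none of $f$, $c$, $\ell$ and $g$. It raises $\hat c_e$ to $c_e$, so the invariants persist.

\emph{Advance.} By (I2), $\lambda$ does not decrease. It moves to the smallest deadline, so (I2) still holds. Now consider a cycle $C$, with $c$ and $\ell$ taken just before the refresh. If $C$ has no active edge, then $\hat c(C)$ is unchanged. Otherwise, apply the last certificate to the indicator vector of $C$. Since $Kq=1/4$, it gives
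\[
c(C)-\ell(C)=g(C)\ge-\ell(C)/4.
\]
By (I2), the new value of $\lambda$ satisfies $\hat c_{e'}\ge c_{e'}-\ell_{e'}/4$ for every edge $e'$. Hence $\hat c(C)\ge\ell(C)/2$. Every active edge has length greater than $\delta$ by line~\ref{line:freeze}, so $\hat c(C)>\delta/2$. This proves (I3).

Finally, refreshing the chosen edge $e$ preserves (I1)--(I3) as above, and lowers $c_e$ by $\ell_e/4$. By~\eqref{eq:lf}, it lowers $\Phi$ by $\ell_ef_e/4\ge1/5$.
\end{proof}

\begin{lemma}[Runtime of $\op{Sweep}$]\label{lem:time}
$\op{Sweep}$ terminates in $m^{1+o(1)}$ time.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:inv}, the hypotheses of Lemma~\ref{lem:range} hold after every operation, and also between a push and its refreshes. So $\Phi$ stays in an interval of length $B$. There are thus at most $20B/q^2=O(K^2B)$ pushes and at most $5B$ advances. Each certificate except the last is followed by an advance. The pushes cause $O(K^3B)$ reports, so the data structure receives $O(K^3B)$ operations in total.

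Next we check the ranges required by Theorem~\ref{thm:ds}. Lemma~\ref{lem:range} bounds $\ell_e$ and $1/\ell_e$ polynomially. To bound the costs, note that $\hat c\le3\omega T$ always. An active edge $e$ lies on some cycle, so (I3) gives $\lambda t_e\le\omega+3(n-1)\omega T\le1$. All thresholds therefore lie in $[-2\omega,1]$, and the gradients are polynomially bounded.

The edges to freeze and the smallest deadline are found with two heaps, keyed by $\ell_e$ and by $d_e$. The total time is $O((K+\log m)K^3B)=m^{1+o(1)}$.
\end{proof}

\subsection{Accuracy of the thresholds}

It remains to show that the thresholds approximate the levels. The proof passes through a potential $p^\circ$ that the algorithm never computes.

\begin{lemma}[Accuracy of $\op{Sweep}$]\label{lem:acc}
The returned thresholds satisfy $|a_e-r_e(p^*)|\le4mnTB\delta$ for every edge $e$.
\end{lemma}
\begin{proof}
At termination every cycle has positive cost, by (I3). Let $p^\circ$ be the shortest-path distances from some vertex under the final costs. Then $r_e(p^\circ)$ is at least the final threshold of $e$. Thresholds never decrease, so at every earlier moment the numbers
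\[
s_e:=c_e+p^\circ_i-p^\circ_j=t_e\big(r_e(p^\circ)-a_e\big)
\]
are nonnegative as well. Since $f$ is a circulation, Lemma~\ref{lem:range} gives $\sum_es_ef_e=c^Tf\le2B$. Thus, after every operation and for every edge,
\begin{equation}\label{eq:sandwich}
a_e\le r_e(p^\circ)\le a_e+2B/f_e.
\end{equation}
At the moment when an edge $e$ is frozen we have $\ell_e\le\delta$. By~\eqref{eq:lf} and (I2), at that moment
\begin{equation}\label{eq:frozen}
f_e\ge\frac1{2\delta}\qquad\text{and}\qquad\lambda-\frac\delta4\le a_e\le\lambda.
\end{equation}
In particular, the final threshold of $e$ is within $4B\delta$ of $r_e(p^\circ)$.

Now fix a cut $S$. Consider the first moment at which an edge of $\Out(S)\cup\In(S)$ is frozen, and let $\lambda_S$ be the value of $\lambda$ at that moment. Every edge of the cut is frozen then or later. By~\eqref{eq:frozen} its final threshold is at least $\lambda_S-\delta/4$, and hence so is its value under $p^\circ$.

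At the same moment, the flow leaving $S$ equals the flow entering $S$, and by~\eqref{eq:frozen} both are at least $1/(2\delta)$. So each of $\Out(S)$ and $\In(S)$ contains an edge $e'$ with $f_{e'}\ge1/(2m\delta)$. Its current threshold is at most $\lambda_S$, so~\eqref{eq:sandwich} gives $r_{e'}(p^\circ)\le\lambda_S+4mB\delta$.

Both minima of the cut therefore lie in $[\lambda_S-\delta/4,\ \lambda_S+4mB\delta]$. Since $S$ was arbitrary, $p^\circ$ has imbalance at most $5mB\delta$. Lemma~\ref{lem:stable} now gives
\[
|a_e-r_e(p^*)|\le4B\delta+\osc(p^\circ-p^*)\le4B\delta+\tfrac52mnTB\delta\le4mnTB\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Run $\op{Sweep}$. Take a spanning tree of the underlying undirected graph, and compute $p$ such that $r_e(p)=a_e$ on its edges. Across a tree edge, $p-p^*$ changes by $t_e|a_e-r_e(p^*)|$. By Lemma~\ref{lem:acc},
\[
\osc(p-p^*)\le4mn^2T^2B\delta.
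\]
Since $B$ grows only logarithmically in $1/\delta$, some $\delta=m^{-O(1)}$ makes this at most $\omega/R$. The runtime is given by Lemma~\ref{lem:time}.
\end{proof}

\section{Efficient refinement}\label{sec:refine}

Suppose that $\osc(p-p^*)\le\theta$. Sort the edges by $r_e(p)$, and split the list wherever two consecutive values differ by more than $3\theta$. We call the resulting parts the \emph{blocks} of $(p,\theta)$.

\subsection{Compressing the weights}

\begin{lemma}[Compression]\label{lem:compress}
Given $p$ and $\theta>0$ with $\osc(p-p^*)\le\theta$, line~\ref{line:compress} of Algorithm~\ref{alg:frame} can be performed in $O(m\log m)$ time.
\end{lemma}
\begin{proof}
Translate the values in each block by a common amount, so that the smallest value overall is $0$ and consecutive blocks are exactly $3\theta$ apart. The new values $\tilde r_e$ lie in $[0,3m\theta]$. Put $\tilde w_e:=\tilde r_et_e$.

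Let $z=p^*-p$ and $y_e=(z_i-z_j)/t_e$, so that $|y_e|\le\theta$. The levels of $G$ are $r_e(p)+y_e$, and the reduced values of $\tilde w$ under $z$ are $\tilde r_e+y_e$. For two edges in one block, the difference is the same in both vectors. For two edges in different blocks, the edge in the higher block is larger in both vectors, by at least $3\theta-2\theta$. So the two vectors order the edges identically, including ties. Being balanced depends only on this order, so $z$ is balanced for $\tilde w$.
\end{proof}

\subsection{Rounding to the exact solution}

Let $\gamma$ be the smallest difference between two distinct levels, with $\gamma=\infty$ if all levels are equal.

\begin{lemma}[Rounding]\label{lem:round}
Given $p$ and $\theta$ with $\osc(p-p^*)\le\theta$, an $O(m\log m)$-time procedure either outputs $p^*$ or reports failure. It does not fail if $5\theta<\gamma$.
\end{lemma}
\begin{proof}
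Suppose first that $5\theta<\gamma$. Under $p$, edges of equal level differ by at most $2\theta$, and edges of different levels differ by more than $3\theta$. So the blocks are exactly the sets of edges of equal level, in increasing order.

Process the blocks in that order. Maintain the weakly connected components formed by the processed edges, together with $p^*$ up to one unknown constant per component. For the next block, contract the components and discard the edges that become loops. If any edge remains, then by Lemma~\ref{lem:cycles} the remaining edges contain a cycle of the contracted graph. The common level $\nu$ of the block satisfies $\nu t_e=w_e+p_i^*-p_j^*$ on each of its edges. Summing around the cycle cancels the unknown constants and determines $\nu$. The same equations, along a spanning forest of the remaining edges, then merge the components. Always relabelling the smaller component keeps the total time at $O(m\log m)$. At the end there is one component, and we have $p^*$.

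In general we run this procedure, fail if a required cycle is missing, and otherwise test the resulting potential by Lemma~\ref{lem:cycles}. To do so, group the edges by reduced value and scan the groups in increasing order. For each group, contract the components of the earlier groups, and check that every edge has both ends in one strongly connected component of the graph formed by the group. If all earlier checks have passed, then the contracted components are strongly connected through earlier edges. So this is exactly the condition of Lemma~\ref{lem:cycles}, and it is tested in $O(m\log m)$ time.
\end{proof}

\section{Concluding the algorithm}\label{sec:final}

\subsection{Accuracy and runtime}

\begin{theorem}[Main result]\label{thm:main}
Let $G$ be a strongly connected digraph with real weights and transit times in $[1,m^{O(1)}]$, and let $\eps>0$. A potential $p$ with $\osc(p-p^*)\le\eps$ can be computed deterministically in $m^{1+o(1)}\log(2+\Wmax/\eps)$ time. In particular, $|r_e(p)-r_e(p^*)|\le\eps$ for every edge $e$.
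\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:frame}. Implement line~\ref{line:compress} by Lemma~\ref{lem:compress}, and line~\ref{line:opt} by Theorem~\ref{thm:opt} with $W=3mT\theta$ and $R=6mT$. There are $O(\log(2+nT\Wmax/\eps))$ rounds, each taking $m^{1+o(1)}$ time. Correctness follows from Observation~\ref{obs:frame}.
\end{proof}

\subsection{Exact solutions}

\begin{theorem}[Exact solution]\label{thm:exact}
In the setting of Theorem~\ref{thm:main}, $p^*$ can be computed exactly in $m^{1+o(1)}\log(2+\Wmax/\gamma)$ time, without knowledge of $\gamma$.
\end{theorem}
\begin{proof}
Run the rounds of Algorithm~\ref{alg:frame}, and try Lemma~\ref{lem:round} before each one. Stop at the first success, which occurs at the latest when $5\theta<\gamma$.
\end{proof}

\begin{theorem}[Smoothed runtime]\label{thm:smooth}
Fix the graph and the transit times. Let the weights be independent random variables in $[-1,1]$ with densities at most $\phi$. Then $\Pr[\gamma\le s]\le m^2nT\phi s$ for every $s>0$, and $p^*$ is computed exactly in expected time $m^{1+o(1)}\log(2+\phi)$.
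\end{theorem}

The proof rests on the following monotonicity property.

\begin{lemma}[Raising one weight]\label{lem:raise}
Raise the weight of one edge $e$ by $h>0$, and let $r$ and $r'$ be the vectors of levels before and after. Then (i) $r'_{e'}=r_{e'}$ whenever $r_{e'}<r_e$, and (ii) $r'_e\ge r_e+h/(nT)$.
\end{lemma}
\begin{proof}
Let $z$ be the new balanced potential minus the old one. Take a threshold cut $S$ of $z$ with jump $J$, and let $\nu$ be the common minimum of $r$ on $\Out(S)$ and $\In(S)$. Every edge leaving $S$ rises by at least $J/T$. Since the new potential is balanced, every edge entering $S$ also has new level at least $\nu+J/T$. But every entering edge other than $e$ falls. So the entering edge that attains $\nu$ must be $e$. This gives
\[
\nu=r_e\qquad\text{and}\qquad r'_e\ge r_e+J/T.
\]
An edge of level below $r_e$ therefore crosses no threshold cut. Its two ends have equal values of $z$, which proves (i).

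If $\osc(z)\ge(1-1/n)h$, then some jump is at least $h/n$, and (ii) follows from the display. Otherwise $r'_e-r_e\ge(h-\osc(z))/t_e\ge h/(nT)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Fix edges $e\ne e'$ and condition on all weights except $w_e$. By Lemma~\ref{lem:raise}(i), the level of $e'$ is the same number $\nu$ for all values of $w_e$ that put $e$ strictly above $e'$. By (ii), the values of $w_e$ that put the level of $e$ in $(\nu,\nu+s]$ lie in an interval of length $nTs$. So $0<r_e(p^*)-r_{e'}(p^*)\le s$ has probability at most $nT\phi s$. A union bound over pairs proves the first claim. Integrating this tail bound gives $\mathbb E\log(2+1/\gamma)=O(\log(2+m^2nT\phi))$, and Theorem~\ref{thm:exact} gives the runtime.
\end{proof}

\subsection{Applications}\label{ssec:apps}

A nonnegative matrix is \emph{max-balanced} if, for every cut, the largest entry leaving it equals the largest entry entering it. In particular, each row and the corresponding column have the same largest off-diagonal entry.

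\begin{corollary}[$\ell_\infty$ Matrix Balancing]
Let $A$ be an irreducible nonnegative matrix with $m$ nonzero entries, all in $[1,\kappa]$. One can compute a positive diagonal matrix $D$ such that every entry of $DAD^{-1}$ is within a factor $e^{\pm\eps}$ of the corresponding entry of the max-balanced scaling of $A$. This takes $m^{1+o(1)}\log(2+\eps^{-1}\log\kappa)$ time and $O(m)$ evaluations of $\log$ and $\exp$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $w_{ij}=-\log A_{ij}$ and $t\equiv1$, and set $D_{ii}=e^{-p_i}$. The nonzero off-diagonal entries of $DAD^{-1}$ are then $e^{-r_{ij}(p)}$.
\end{proof}

Next, consider a connected undirected graph with edge lengths $t_{ij}$ and with prescribed values on a nonempty set of \emph{terminals}. The \emph{absolutely minimal Lipschitz extension} is the function $u$ on the vertices that takes these values and lexicographically minimizes the slopes $|u_i-u_j|/t_{ij}$, sorted in decreasing order~\cite{KRSS}.

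\begin{corollary}[Lipschitz extension]
If the lengths lie in $[1,m^{O(1)}]$ and the terminal values lie in $[-1,1]$, then the absolutely minimal Lipschitz extension can be computed to $\ell_\infty$ error $\eps$ in $m^{1+o(1)}\log(2+1/\eps)$ time.
\end{corollary}
\begin{proof}
Let $b$ equal the prescribed values on the terminals and zero elsewhere. Replace each edge by two opposite arcs, where $(i,j)$ has weight $b_i-b_j$ and transit time $t_{ij}$. Merge all terminals into one vertex, and normalize potentials to vanish there. The extensions are exactly the functions $u=b+p$, and the reduced values are the slopes of $u$, each taken with both signs. Maximizing the sorted reduced values is thus the same as minimizing the sorted slopes. Apply Lemma~\ref{lem:exist} and Theorem~\ref{thm:main}.
\end{proof}

Finally, an \emph{assignment game} is given by a bipartite graph with $m$ edges of positive value $A_{ij}$ and no isolated vertices. Its core is the nonempty set of optimal dual solutions $(u,v)$ of the maximum-weight matching LP~\cite{ShSh}. Its \emph{nucleolus} is the point of the core that lexicographically maximizes the sorted vector of the excesses $u_i$, $v_j$ and $u_i+v_j-A_{ij}$~\cite{Hub,SR}.

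\begin{corollary}[Nucleolus]
If the values are integers bounded by $m^{O(1)}$, then the nucleolus of an assignment game can be computed to $\ell_\infty$ error $\eps$ in $m^{1+o(1)}\log(2+1/\eps)$ time.
\end{corollary}
\begin{proof}
Compute a maximum-weight matching in $m^{1+o(1)}$ time~\cite{Det}. Create a vertex for each matched pair, and one more vertex $0$. For a player $k$, let $[k]$ be the vertex of its pair and $M_k$ the value of that pair. For an unmatched player, put $[k]=0$ and $M_k=0$. By complementary slackness, the core consists of the payoffs
\[
u_i=p_{[i]},\qquad v_j=M_j-p_{[j]},\qquad\text{where }p_0=0,
\]
for which all excesses are nonnegative. The excesses are the reduced weights of the arcs $([i],0)$, $(0,[j])$ and $([i],[j])$, with weights $0$, $M_j$ and $M_j-A_{ij}$ respectively. These $O(m)$ arcs form a strongly connected digraph. Since the core is nonempty, the lexicographic maximizer over all $p$ has nonnegative excesses, and so it is the nucleolus. Apply Theorem~\ref{thm:main}.
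\end{proof}

\end{document}
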